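\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\nld}[1]{{\|#1\|}_{L^2}}
\newcommand{\nh}[1]{{\|#1\|}_{H^1}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{claim}[theo]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\title{Inelasticity of the collision of two solitons for nonlinear Schr\"odinger equations in dimensions two and three}
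\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the equation $i\partial_tu+\Delta u+f(|u|^2)u=0$ in dimensions $2$ and $3$, for smooth energy subcritical nonlinearities, including the cubic one. Let $u$ converge exponentially, as $t\to-\infty$, to a sum of two solitons with different velocities. We prove that $u$ never converges to a sum of two solitons as $t\to+\infty$. More precisely, either $u$ is unbounded in $H^1$, or a positive amount of mass leaves the collision sideways. There is no restriction on the frequencies, the relative speed, the phases or the impact parameter, and the solitons may be unstable. The proof shows that in the absence of such an emission, the tail of one soliton would cross the other without being scattered, and that this is impossible.
\end{abstract}

\section{Introduction}

\subsection{The nonlinear Schr\"odinger equation}

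Let $d\in\{2,3\}$. This paper deals with the equation
\begin{equation}\label{eq:NLS}\tag{NLS}
i\partial_tu+\Delta u+F(u)=0,\qquad F(u)=f(|u|^2)u,\qquad (t,x)\in\R\times\R^d .
\end{equation}
We assume throughout that $f\in C^\infty([0,+\infty),\R)$ satisfies
\begin{equation}\label{eq:f}
f(s)\sim f_0s^l\ \text{ as } s\to0,\qquad |f'(s)|\leq C(1+s)^{\frac{p-3}{2}},
\end{equation}
for some $f_0\neq0$, some integer $l\geq1$ and some $p\geq3$, with $p<5$ if $d=3$. Examples are the cubic equation $f(s)=s$, the saturated equation $f(s)=s/(1+s)$ and, if $d=2$, the cubic-quintic equation $f(s)=s-s^2$.

The Cauchy problem is locally well posed in $H^1$, and a solution which stays bounded in $H^1$ is global \cite{cazenave}. The mass $\int|u|^2$, the momentum $\Im\int\bar u\nabla u$ and the energy are conserved. In the last two examples, these laws bound every solution in $H^1$.

Let $\omega_j>0$, and let $Q_j\in H^1$ be a positive radial solution of $\Delta Q_j-\omega_jQ_j+F(Q_j)=0$. For $v_j,x_j\in\R^d$ and $\gamma_j\in\R$, the \emph{soliton}
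\[ R_j(t,x)=e^{i\Gamma_j(t,x)}Q_j(x-v_jt-x_j),\qquad \Gamma_j=\tfrac12v_j\cdot x-\tfrac14|v_j|^2t+\omega_jt+\gamma_j, \]
solves \eqref{eq:NLS}. We call \emph{incoming two-soliton} an $H^1$ solution such that $v_1\neq v_2$ and, for some $\beta_0>0$,
\begin{equation}\label{eq:incoming}
\nh{u(t)-R_1(t)-R_2(t)}=O(e^{\beta_0t})\quad\text{as } t\to-\infty .
\end{equation}
Such solutions were constructed by Merle \cite{merle} for the $L^2$ critical power, by Martel and Merle \cite{mm:nls} for stable solitons, and by C\^ote, Martel and Merle \cite{cmm} for supercritical powers. See also \cite{cotelecoz,cf}. When the solitons are unstable, $u$ is in general not determined by $R_1$ and $R_2$.

The collision problem asks what becomes of $u$ as $t\to+\infty$. For the cubic equation in dimension one, which is integrable, the two solitons come out and nothing else does \cite{zs}. This is expected to fail for nonintegrable equations (see the survey \cite{martel:icm}). The rigorous descriptions of collisions that we know for \eqref{eq:NLS} are perturbative, and hold on long but finite time intervals. They include those of Abou Salem, Fr\"ohlich and Sigal \cite{afs} for fast solitons, and of Perelman \cite{perelman} for a large and a small soliton in dimension one.

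\subsection{The generalized Korteweg-de Vries equation case}

More is known for $\partial_tu+\partial_x^3u+\partial_x(u^p)=0$. The solutions converging to one soliton, or to a sum of solitons with distinct speeds, in \emph{one} time direction are classified. This is due to Martel \cite{martel:N} for $p\leq5$ and to Combet \cite{combet,combet:multi} for $p>5$. In particular, \cite{combet} constructs the special solutions which converge to a single unstable soliton, following Duyckaerts, Merle and Roudenko \cite{duymerle,duy}, and raises the question of their behavior in the other time direction.

For two solitons and $p=4$, Martel and Merle proved that the collision is inelastic when the speeds are very different \cite{mm:annals}, nearly equal \cite{mm:inv}, or have a ratio in $(\frac34,1)$ \cite{mm:imrn}. Mu\~noz \cite{munoz} treated small solitons for general nonlinearities. Inelasticity is also known for the energy critical wave equation in dimension five \cite{mm:wave}, whose solitons decay algebraically.

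We borrow from \cite{mm:imrn} the idea of finding, in the interaction of two distant solitons, a spatial tail which is incompatible with a pure behavior in the other time direction. For Korteweg-de Vries equations this idea relies on the fact that all linear waves move to the left, so that exponential decay on one side is propagated by the flow. The Schr\"odinger flow has no such property.

\subsection{Main result and outline of the paper}

\begin{theo}\label{th:main}
Let $d\in\{2,3\}$ and assume \eqref{eq:f}. Let $u$ be an incoming two-soliton, numbered so that $\omega_1\leq\omega_2$, and let $V=|v_1-v_2|$. Suppose that $u$ is bounded in $H^1$ on its interval of existence, hence global. Then, for every unit vector $\theta$ such that $0<\theta\cdot(v_1-v_2)<V$ and every $\rho<V$,
\[ \limsup_{t\to+\infty}\int_{\theta\cdot(x-v_2t)>\rho t}|u(t,x)|^2\,dx>0 . \]
\end{theo}

Seen from the second soliton, mass is thus sent at speed at least $V$ in a whole hemisphere of directions. Two solitons cannot achieve this and conserve the momentum.

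\begin{cor}[Nonexistence of pure two-solitons]\label{th:pure}
Let $u$ be an incoming two-soliton and let $1\leq N\leq d$. There are no solitons $R_1^+,\dots,R_N^+$ with distinct velocities such that $u$ is global and
\[ \lim_{t\to+\infty}\Big\|u(t)-\sum_{j=1}^NR_j^+(t)\Big\|_{H^1}=0 . \]
For the cubic equation in dimension two, this holds for every $N$.
\end{cor}

\begin{rem}
The outgoing frequencies and velocities are arbitrary, and no rate is assumed as $t\to+\infty$. We make no stability or nondegeneracy assumption on $Q_1$ and $Q_2$. To our knowledge, no inelasticity result was available for \eqref{eq:NLS} in dimension $d\geq2$, even in a perturbative regime.
\end{rem}

\begin{rem}
The exponential rate in \eqref{eq:incoming} is part of the hypothesis. It is satisfied by the solutions constructed in \cite{merle,mm:nls,cmm,cotelecoz}. The theorem does not say whether the escaping mass disperses or forms additional solitons.
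\end{rem}

Let us describe the proof. Long before the collision, the second soliton sees the tail of the first one as a plane wave with a complex wave vector. It scatters this tail into a spherical wave which decays like $e^{-\sqrt{\omega_1}|x|}$. In section \ref{sec:prelim}, we prove that the amplitude of this wave does not vanish identically. In section \ref{sec:past}, we remove the unstable modes by means of expansions like those of \cite{combet,duy}, and obtain an almost sharp bound on the remainder. In section \ref{sec:half}, we show that if no mass escapes in the direction $\theta$, then the remainder decays in this direction strictly faster than the spherical wave. The contradiction is drawn in section \ref{sec:end}.

\section{Preliminary results}\label{sec:prelim}

\begin{notation}
We fix $u$ and $\theta$ as in theorem \ref{th:main}.
\begin{enumerate}[(a)]
\item By the invariances of the equation, we assume $v_2=x_2=0$ and $\gamma_2=0$. We write $v_1=V\theta_0$, so that $0<\theta\cdot\theta_0<1$, and $x=x'+z\theta$ with $x'\perp\theta$.
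\item We set $k_j=\sqrt{\omega_j}$, $r_j=|x-v_jt-x_j|$, and
\begin{equation}\label{eq:kappa}
\mu=k_1V,\qquad \kappa=\tfrac V2+ik_1,\qquad \lambda_*=\mu+i\big(\omega_1-\omega_2-\tfrac{V^2}4\big).
\end{equation}
Then $\kappa^2=i\lambda_*-\omega_2$. Since $\omega_1\leq\omega_2$, the number $\lambda_*$ is not real.
\item $\langle\cdot,\cdot\rangle$ is the \emph{bilinear} $L^2$ pairing, and $DF$ is the real differential of $F$.
\item For a function $G$ of $(t,x)$, we set $[G]_t=\int_{t-1}^t\nld{G(t')}\,dt'$.
\item The positive constants $C,c,\delta$ may change from line to line.
\end{enumerate}
\end{notation}

By standard ODE arguments, $Q_j$ is smooth, its derivatives are $O(e^{-k_j|x|})$, and
\begin{equation}\label{eq:Q}
Q_j(x)\sim q_j|x|^{-\frac{d-1}2}e^{-k_j|x|}\quad\text{as }|x|\to\infty,\qquad q_j>0 .
\end{equation}

\subsection{A pointwise estimate}

\begin{claim}\label{th:point}
There exists $\vartheta\in(0,1)$ with the following property. Let $\eps=u-U$, where $U(t)$ is bounded in $H^1\cap W^{1,\infty}$. Then there is a function $D\geq1$ with $\sup_t\int_{t-1}^tD<\infty$ such that
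\begin{equation}\label{eq:point}
(|\eps|+|\eps|^{p-1})(t,x)\leq D(t)\,\|\eps(t)\|_{L^2(\{y\,:\ \theta\cdot y>z\})}^{\vartheta}.
\end{equation}
\end{claim}

\begin{proof}
Choose an admissible pair $(q,r)$ with $q>p-1$ and $r>d$. If $d=3$, this means $p-1<q<4$. The Cauchy theory bounds $u$ in $L^q_tW^{1,r}_x\subset L^q_tC^\alpha_x$, for some $\alpha>0$, uniformly on intervals of length one. It remains to use the interpolation inequality $\|\eps\|_{L^\infty}\leq C\nld{\eps}^\vartheta\|\eps\|_{C^\alpha}^{1-\vartheta}$ on a half-space.
\end{proof}

\subsection{The linearized equation}

We drop the index $j$ in this subsection. The linearization of \eqref{eq:NLS} at $e^{i\omega t}Q$, written for $H=(h,\bar h)$ where $u=e^{i\omega t}(Q+h)$, is $\partial_tH=\cL H$ with
\[ \cL=iJ(\Delta-\omega+W),\qquad J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad W=\begin{pmatrix}A&B\\B&A\end{pmatrix}. \]
Here $A=f(Q^2)+f'(Q^2)Q^2$ and $B=f'(Q^2)Q^2$. Let $\cS$ be the space of smooth functions all of whose derivatives are $O(e^{-k'|x|})$ for some $k'>k$.

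\begin{claim}\label{th:spec}
\begin{enumerate}[(i)]
\item In $\{\Re\lambda>0\}$, the spectrum of $\cL$ on $L^2$ consists of finitely many real eigenvalues of finite multiplicity. We denote by $P$ the associated spectral projection, which may be zero.
\item For all $\delta>0$ and $t\geq0$, $\|e^{t\cL}(1-P)\|_{L^2\to L^2}\leq C_\delta e^{\delta t}$.
\item If $\lambda>0$, $Z\in L^2$ and $(\lambda-\cL)Z\in\cS$, then $Z\in\cS$. The ranges of $P$ and $P^*$ are contained in $\cS$.
\end{enumerate}
\end{claim}

\begin{proof}
The first two facts are classical, and we only recall why they hold.

(i) The essential spectrum lies in $i\R$. Let $L_\pm=-\Delta+\omega-(A\pm B)$. Since $L_-Q=0$ and $Q>0$, we have $L_-\geq0$. If $\lambda\neq0$ is an eigenvalue of $\cL$, then $-\lambda^2$ is an eigenvalue of the symmetric operator $L_-^{1/2}L_+L_-^{1/2}$. Finally, $L_+$ has finite Morse index.

(ii) See \cite{gjls}. By Duhamel's formula and local smoothing, $e^{t\cL}$ is a compact perturbation of a unitary operator. Its spectrum outside the closed unit disk therefore consists of eigenvalues, and these come from eigenvalues of $\cL$.

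(iii) By elliptic regularity $Z\in H^\infty$, so that $WZ\in\cS$. The kernels of $(-\Delta+\omega\pm i\lambda)^{-1}$ decay at the rate $\Re\sqrt{\omega\pm i\lambda}>k$, hence $Z\in\cS$. The same argument applies to $\cL^*$.
\end{proof}

\subsection{The scattering amplitude}

From now on, $W$, $A$ and $B$ refer to the second soliton. By \eqref{eq:f} and \eqref{eq:Q}, with $\Lambda=2lk_2\geq2k_1$,
\begin{equation}\label{eq:A}
|W(x)|\leq Ce^{-\Lambda|x|},\qquad A(x)\sim(l+1)f_0q_2^{2l}\,|x|^{-l(d-1)}e^{-\Lambda|x|}.
\end{equation}
Let
\[ \cH(\lambda)=i\lambda J+\Delta-\omega_2+W=iJ(\lambda-\cL_2). \]
By claim \ref{th:spec}, $\cH(\lambda):H^2\to L^2$ is invertible for $\lambda$ close to $\lambda_*$. For $K\in\C^d$, let $e_K=(e^{iK\cdot x},0)$, and define
\begin{equation}\label{eq:amp}
\cA(K,K')=\int A(x)e^{i(K'-K)\cdot x}\,dx-\langle We_{K'},\cH(\lambda_*)^{-1}We_{-K}\rangle .
\end{equation}
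The first term is holomorphic for $|\Im(K-K')|<\Lambda$. The second one is holomorphic for $|\Im K|<\Lambda$ and $|\Im K'|<\Lambda$. Both are invariant under simultaneous real rotations of $K$ and $K'$.

We use orthonormal coordinates $(y_1,y_2)$ in the plane spanned by $\theta_0$ and $\theta$, such that $\theta_0=(1,0)$ and $\theta=(\cos\phi_0,\sin\phi_0)$ with $0<\phi_0<\frac\pi2$. Let $K(\phi)=\kappa(\cos\phi,\sin\phi)$.

\begin{prop}\label{th:amp}
The function $\phi\mapsto\cA(K(\phi),K(0))$ is holomorphic in a connected neighborhood of $[0,\frac\pi2]$, and it is not identically zero.
\end{prop}

The proof uses a principle familiar from potential scattering: the nearest singularity in the momentum transfer belongs to the Born term alone.

\begin{proof}
For $\phi\in[0,\frac\pi2]$, we have $|\Im K(\phi)|=k_1$ and $|\Im(K(\phi)-K(0))|\leq\sqrt2k_1<\Lambda$. This proves the first assertion.

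Suppose that the function vanishes identically. By rotation, $\cA(K(\phi),K(-\phi))=0$ for small real $\phi$, hence for small complex $\phi$. For $0\leq s\leq\Lambda$, set
\[ K_s^\pm=\Big(\sqrt{\kappa^2+s^2/4},\ \pm\,is/2\Big). \]
Since $\Im\kappa^2>0$, the square root is analytic in $s$ and its imaginary part lies in $(0,k_1]$. Hence $|\Im K_s^\pm|^2\leq k_1^2+\Lambda^2/4<\Lambda^2$. It follows that $\cA(K_s^+,K_s^-)$ is analytic on $[0,\Lambda)$. It vanishes for small $s$, hence on $[0,\Lambda)$.

The second term of \eqref{eq:amp} is analytic along this path up to and including $s=\Lambda$. So all the derivatives of the first term, which are $\int y_2^nAe^{sy_2}$, stay bounded as $s\uparrow\Lambda$. But by \eqref{eq:A}, $A$ has a constant sign outside a ball, and $\int y_2^n|A|e^{\Lambda y_2}=+\infty$ for $n$ large and even. This contradicts Fatou's lemma.
\end{proof}

\section{The solution before the collision}\label{sec:past}

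The interaction of the two solitons has size at most $e^{\mu t}$. Unstable modes may be much larger, so we include them in the profiles.

\subsection{A family of approximate solutions}

Let $e_*$ be the smallest positive eigenvalue of $\cL_1$ and $\cL_2$, with $e_*=1$ if there is none. A \emph{term of exponent $\lambda$} is a function $e^{\lambda t}Z(t,x)$, where $Z$ is a polynomial in $t$ with coefficients in $\cS$.

\begin{defi}
A \emph{profile} for $Q=Q_j$ is a finite sum $h$ of terms of exponents $\geq e_*$ such that, for some $k'>k$ and all $t\leq0$,
\begin{equation}\label{eq:profile}
|i\partial_th+\Delta h-\omega h+F(Q+h)-F(Q)|\leq Ce^{2\mu t}e^{-k'|x|}.
\end{equation}
\end{defi}

For instance, $h=0$ is a profile. The next lemma follows the construction of approximate special solutions in \cite{duymerle,duy,combet}.

\begin{lem}\label{th:profile}
Let $h$ be a profile. Let $Y=(Y^1,\overline{Y^1})$ belong to the range of $P$ and involve only eigenvalues $\geq\beta$, and let $h^0$ be the first component of $e^{t\cL}Y$. Then there is a profile $\tilde h$ such that $\tilde h-h-h^0$ is a finite sum of terms of exponents $\geq\beta+e_*$.
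\end{lem}

\begin{proof}
Replacing $h$ by $h+h^0$ adds $F(Q+h+h^0)-F(Q+h)-DF(Q)h^0$ to the error in \eqref{eq:profile}. By Taylor's formula at a high order, this is a finite sum of terms of exponents $\geq\beta+e_*$, up to an acceptable remainder.

If $G$ is a term of exponent $\lambda>0$, the equation $(\partial_t-\cL)H=G$ has a solution which is a term of the same exponent. Indeed, $\lambda-\cL$ is invertible on the range of $1-P$, and on the range of $P$ we have a finite dimensional linear ODE. The coefficients belong to $\cS$ by claim \ref{th:spec}, and the form $(h,\bar h)$ can be preserved because $\lambda$ is real.

We cancel the new error terms in this way, which creates terms of exponents $\geq\beta+2e_*$. After finitely many steps, all the remaining exponents exceed $2\mu$.
\end{proof}

Fix a smooth function $\chi_0$, equal to $1$ for $t\leq-1$ and to $0$ for $t\geq0$. Given two profiles $h_1$ and $h_2$, we define for all $t\in\R$
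\begin{gather*}
U_j=e^{i\Gamma_j}\big(Q_j+\chi_0(t)h_j(t)\big)(x-v_jt-x_j),\qquad U=U_1+U_2,\\
\eps=u-U,\qquad S=(i\partial_t+\Delta)U+F(U).
\end{gather*}
Note that $U=R_1+R_2$ for $t\geq0$: the \emph{incoming} solitons are subtracted at all times. We have
\begin{equation}\label{eq:eps}
(i\partial_t+\Delta)\eps=G:=-\big(F(U+\eps)-F(U)\big)-S .
\end{equation}

\begin{lem}[Interaction terms]\label{th:S}
If $a_*>k_1$ is close enough to $k_1$, then for $0\leq a\leq a_*$,
\begin{equation}\label{eq:S}
\nld{e^{az}S(t)}\leq Ce^{\mu t}\quad(t\leq0),\qquad \nld{e^{az}S(t)}\leq Ce^{a(\theta\cdot v_1)t}\quad(t\geq0).
\end{equation}
Moreover, for all $a_0>0$ there is $\delta>0$ such that, for $a_0\leq a\leq a_*$ and $t\leq0$,
\begin{equation}\label{eq:S2}
\nld{e^{az}(S-DF(R_2)R_1)(t)}\leq Ce^{(\mu+\delta)t}.
\end{equation}
\end{lem}

\begin{proof}
Since $\theta\neq\pm\theta_0$, we may assume that
\begin{equation}\label{eq:astar}
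a_*<2k_1,\qquad |a\theta\pm k_1\theta_0|<2k_1\quad\text{for all } a\in[0,a_*].
\end{equation}
The error of each $U_j$ in \eqref{eq:NLS} vanishes for $t\geq0$, and is $O(e^{2\mu t}e^{-k'r_j})$ with $k'>k_1$ for $t\leq0$. It is harmless if $a_*<k'$.

The function $F$ vanishes at order three at the origin, and $|U_j|\leq Ce^{-k_1r_j}$. Therefore
\[ |F(U)-F(U_1)-F(U_2)-DF(U_2)U_1|\leq Ce^{-2k_1r_1-k_1r_2},\qquad |DF(U_2)U_1|\leq Ce^{-k_1r_1-2k_1r_2}. \]
The estimate for $t\geq0$ follows at once. For $t\leq0$, let $y=x-v_1t$. Since $r_1\geq V|t|+\theta_0\cdot x-C$ and $r_2\geq V|t|-\theta_0\cdot y$, we get
\begin{align*}
e^{az-k_1r_1-2k_1r_2}&\leq Ce^{\mu t}\,e^{(a\theta-k_1\theta_0)\cdot x-2k_1|x|},\\
e^{az-2k_1r_1-k_1r_2}&\leq Ce^{(\mu+a\theta\cdot v_1)t}\,e^{(a\theta+k_1\theta_0)\cdot y-2k_1|y|}.
\end{align*}
With \eqref{eq:astar}, this gives \eqref{eq:S}. It also gives \eqref{eq:S2}, because $\theta\cdot v_1>0$ and
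\[ |DF(U_2)U_1-DF(R_2)R_1|\leq Ce^{e_*t/2}e^{-k_1r_1-2k_1r_2}.\qedhere \]
\end{proof}

\subsection{Improvement of the rate of convergence}

\begin{prop}\label{th:rate}
There exist profiles $h_1,h_2$ such that $\nld{\eps(t)}=O(e^{\beta t})$ as $t\to-\infty$, for all $\beta<\mu$.
\end{prop}

\begin{proof}
Suppose that, for some profiles, the estimate holds for all $\beta<\beta_1$, where $\beta_0\leq\beta_1<\mu$. We shall find profiles for which it holds for all $\beta<\beta_2:=\min(\beta_1+\delta,\mu)$. Here $\delta\in(0,e_*/2]$ depends neither on $\beta_1$ nor on the profiles. Starting from $h_1=h_2=0$, the proposition then follows in finitely many steps.

By \eqref{eq:eps}, \eqref{eq:point} and \eqref{eq:S},
\begin{equation}\label{eq:lin}
(i\partial_t+\Delta)\eps+DF(R_1)\eps+DF(R_2)\eps=\mathcal N,\qquad [\mathcal N]_t\leq Ce^{\delta t}\sup_{[t-1,t]}\nld{\eps}+Ce^{\mu t}.
\end{equation}
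Let $\eps_j(t,x)=(e^{-i\Gamma_j}\eps)(t,x+v_jt+x_j)$, $H_j=(\eps_j,\bar\eps_j)$ and $\alpha_j=P_jH_j$.

\medskip
\emph{Step 1. Unstable modes.} The kernel of $P_j$ decays exponentially, so the potential of the other soliton contributes $O(e^{\delta t}\nld{\eps})$ to $\alpha_j'$. Hence $[\alpha_j'-\cL_j\alpha_j]_t=O(e^{\beta t})$ for all $\beta<\beta_2$. Integrating this finite dimensional system, we obtain
\[ \alpha_j(t)=e^{t\cL_j}Y_j+O(e^{\beta t})\quad\text{for all }\beta<\beta_2, \]
where $Y_j$ involves only eigenvalues in $[\beta_1,\beta_2)$. We modify $h_j$ by lemma \ref{th:profile} with $Y=Y_j$. The new remainder, still denoted by $\eps$, satisfies \eqref{eq:lin} and is $O(e^{\beta t})$ for all $\beta<\beta_1$. In addition, we now have $\alpha_j=O(e^{\beta t})$ for all $\beta<\beta_2$.

\medskip
\emph{Step 2. Compactness.} Fix $0<\beta<\beta_1<\beta'<\beta_2$. Suppose that $\nld{\eps(t_n')}\geq e^{\beta't'_n}$ for a sequence $t_n'\to-\infty$. Let $t_n$ maximize $e^{-\beta t}\nld{\eps(t)}$ on $(-\infty,t_n']$, and let $N_n=\nld{\eps(t_n)}$. Then
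\begin{equation}\label{eq:tn}
N_n\geq e^{\beta't_n},\qquad \nld{\eps(t_n+s)}\leq N_ne^{\beta s}\quad\text{for } s\leq0 .
\end{equation}
In particular $N_n^{-1}\mathcal N(t_n+\cdot)\to0$ in $L^1((-\infty,0],L^2)$, and $N_n^{-1}\alpha_j(t_n+\cdot)\to0$.

By local smoothing, $N_n^{-1}H_j(t_n+\cdot)$ is bounded in $L^2_{\rm loc}H^{1/2}_{\rm loc}$. Its time derivative is bounded in $L^1_{\rm loc}H^{-2}$. So a subsequence converges in $L^2_{\rm loc}((-\infty,0]\times\R^d)$. The limit $H$ satisfies
\[ \partial_sH=\cL_jH,\qquad P_jH=0,\qquad \nld{H(s)}\leq Ce^{\beta s}. \]
We write $H(s)=e^{(s-s')\cL_j}H(s')$ and let $s'\to-\infty$. By claim \ref{th:spec} (ii), $H=0$.

By \eqref{eq:tn} and the decay of $Q_j$, it follows that $N_n^{-1}(DF(R_j)\eps)(t_n+\cdot)\to0$ in $L^1((-\infty,0],L^2)$ for $j=1,2$. Duhamel's formula from $-\infty$ in \eqref{eq:lin} now gives $\nld{\eps(t_n)}=o(N_n)$, which is absurd.
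\end{proof}

These profiles are fixed in the rest of the paper.

\section{Exponential decay in a half-space}\label{sec:half}

We argue by contradiction, and assume from now on that the conclusion of theorem \ref{th:main} fails for some $\rho_0<V$. Increasing $\rho_0$, we may suppose that $\rho_0>\theta\cdot v_1>0$. Then
\begin{equation}\label{eq:hyp}
\lim_{t\to+\infty}\int_{z>\rho_0t}|\eps(t)|^2=0 .
\end{equation}
Fix $\rho_1\in(\rho_0,V)$, and $a_*>k_1$ as in lemma \ref{th:S} such that $a_*\rho_1<\mu$. This section proves the following result.

\begin{prop}\label{th:decay}
For all $a\in[0,a_*]$, all $\beta<\mu$ and all $t\leq0$, $\nld{e^{az}\eps(t)}\leq C_\beta e^{\beta t}$.
\end{prop}

\subsection{Local conservation laws}

Let $w$ be bounded in $H^1$ and solve $(i\partial_t+\Delta)w+F(w)=E$. Define the following functions of $(t,z)$:
\begin{gather*}
m=\int|w|^2dx',\qquad j=2\,\Im\int\bar w\,\partial_zw\,dx',\\
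n=2\int\Big(f(|w|^2)|w|^2-\int_0^{|w|^2}f\Big)dx',\qquad \tau=4\int|\partial_zw|^2dx'-n .
\end{gather*}
They are bounded in $L^\infty_tL^1_z$, and they satisfy
\begin{equation}\label{eq:laws}
\begin{aligned}
\partial_tm+\partial_zj&=2\,\Im\int\bar wE\,dx',\\
\partial_tj+\partial_z\tau-\partial_z^3m&=4\,\Re\int\bar E\,\partial_zw\,dx'-2\,\partial_z\,\Re\int\bar wE\,dx'.
\end{aligned}
\end{equation}

The stress $\tau$ has no sign. The next lemma shows that its averages over large boxes are almost nonnegative, with a power gain. This is what allows us to assume no rate in \eqref{eq:hyp}. The proof is a variant of the one dimensional interaction Morawetz identity \cite{cgt,pv}, in which the primitive of the mass is replaced by a Lipschitz truncation.

\begin{lem}\label{th:stress}
There exists $\gamma>0$ such that the following holds for $\ell$ large. Let $\varphi(t,z)$ be smooth, with $0\leq\varphi\leq1$ and with support in a square of side $C\ell$. Assume that its derivatives of orders $1$ to $3$ are bounded by $C/\ell$, and that on its support $\|E\|_{L^1_tL^2_x}\leq1$ and $\|wE\|_{L^\infty_tL^1_x}\leq1/\ell$. Then
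\[ \iint\varphi\tau\,dz\,dt\geq-C\ell^{1-\gamma}. \]
\end{lem}

\begin{proof}
Let $\eta=\ell^{-1/2}$ and $\zeta(z)=\eta^{1/2}(1-\eta^{1/2}|z|)_+$. With convolutions in $z$ only, set
\[ \bar m=\zeta*(\varphi m),\qquad \bar\jmath=\zeta*(\varphi j),\qquad M(t,z)=\int_{-\infty}^z\bar m . \]
Let $I$ be an interval of length $C\ell$ which contains the supports in $z$ of $\bar m$ and $\bar\jmath$, with a margin $\ell$. By \eqref{eq:laws}, $\partial_tM=-\bar\jmath+e$ with $|e|\leq C/\ell$.

\medskip
\emph{Step 1. Truncation.} Let $\Phi(t)$ be the projection of $M(t)$, in $L^2(I)$, on the closed convex set $\{0\leq\partial_z\Phi\leq\eta\}$. Truncating a function at the levels $0$ and $\sup M$ preserves this set and reduces the distance to $M$. Hence $0\leq\Phi\leq\sup M\leq C$. We claim that
\begin{equation}\label{eq:contact}
\partial_z\Phi=\eta\quad\text{almost everywhere on }\{\bar m>\eta\}.
\end{equation}
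Let $\Theta$ be the primitive of $M-\Phi$ which vanishes at the left end of $I$. The variational inequality of the projection shows that $\Theta$ also vanishes at the right end, that $\partial_z\Phi=\eta$ on $\{\Theta<0\}$, and that $\partial_z\Phi=0$ on $\{\Theta>0\}$. On a component of the last set, $\Theta$ would be convex with zero boundary values, so this set is empty. Almost everywhere on $\{\Theta=0\}$, we have $\partial_z^2\Theta=0$, and so $\bar m=\partial_z\Phi\leq\eta$. This proves \eqref{eq:contact}.

A projection on a convex set satisfies
\[ \nld{\Phi(t)-\Phi(t')}^2\leq\langle\Phi(t)-\Phi(t'),M(t)-M(t')\rangle . \]
Thus $\Phi$ is Lipschitz with values in $L^2(I)$, and $\nld{\partial_t\Phi}^2\leq\langle\partial_t\Phi,\partial_tM\rangle$ for almost all $t$. Consequently,
\begin{equation}\label{eq:sign}
\langle\partial_t\Phi,\bar\jmath\rangle\leq\langle\partial_t\Phi,e\rangle-\nld{\partial_t\Phi}^2\leq\tfrac14\|e\|_{L^2(I)}^2\leq C/\ell .
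\end{equation}

\emph{Step 2. Morawetz identity.} Let $\Psi=\zeta*\Phi$. On the support of $\varphi$, we have
\[ 0\leq\partial_z\Psi\leq\eta,\qquad |\Psi|+|\partial_z^2\Psi|\leq C,\qquad |\partial_z^3\Psi|\leq C\eta^2 . \]
We integrate over all times the identity $\frac d{dt}\langle\Phi,\bar\jmath\rangle=\langle\partial_t\Phi,\bar\jmath\rangle+\int\Psi\,\partial_t(\varphi j)$. The terms containing $E$ or a derivative of $\varphi$ contribute $O(1)$, and the term $\varphi m\,\partial_z^3\Psi$ contributes $O(\ell\eta^2)=O(1)$. By \eqref{eq:laws} and \eqref{eq:sign},
\[ \iint\varphi\,\tau\,\partial_z\Psi\geq-C . \]
Let $\sigma=\partial_z\Psi/\eta\in[0,1]$. Since $\tau\geq-|n|$, we deduce that
\begin{equation}\label{eq:stress}
\iint\varphi\tau\geq-C\ell^{1/2}-\iint(1-\sigma)\varphi|n| .
\end{equation}

\emph{Step 3. The nonlinear term.} Fix $t$ and cut the $z$ axis into unit intervals $I_i$. Let $m_i$ and $b_i$ be the squares of the $L^2$ and $H^1$ norms of $w$ on the slab $\{z\in I_i\}$. We have $|n|\leq C\int(|w|^4+|w|^{p+1})dx'$. So the Gagliardo-Nirenberg inequality and the bound $m_i\leq b_i\leq C$ give $\int_{I_i}|n|\leq Cm_i^cb_i$ for some $c\in(0,1)$. We distinguish two cases.
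\begin{itemize}
\item If $\int_{I_i}\varphi m\leq\eta^{1/4}$, then $m_i\sup_{I_i}\varphi\leq\eta^{1/4}+C/\ell$. Hence $\int_{I_i}\varphi|n|\leq C\eta^{c/4}b_i$.
\item Otherwise, let $z_0\in I_i$. Then $\bar m(z)>\eta$ whenever $\eta^{1/2}|z-z_0|\leq1-3\eta^{1/4}$. By \eqref{eq:contact}, $1-\sigma(z_0)\leq C\eta^{1/2}$.
\end{itemize}
Since $\sum b_i\leq C$, the last integral in \eqref{eq:stress} is at most $C\ell\eta^{c/4}$.
\end{proof}

\subsection{Step 1: Polynomial decay}

We work in wedges whose edge lies in the distant past. For $T\geq2$, set
\[ s=t+T,\qquad Z=z+\rho_0T,\qquad M_T(v,s)=\int_{Z>vs}|\eps(t,x)|^2\,dx\qquad(v>\rho_0,\ s\geq T/2). \]
The condition $Z>vs$ reads $z>vt+(v-\rho_0)T$. Constants may depend on $v$, but not on $T$. We rewrite \eqref{eq:eps} as
\[ (i\partial_t+\Delta)\eps+F(\eps)=E,\qquad |E|\leq C|U|(|\eps|+|\eps|^{p-1})+|S| . \]

For each $v>\rho_0$ and $s\geq T/2$, we have
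\begin{equation}\label{eq:E}
\big[\mathbf 1_{Z>vs}(1+|x|)E\big]_t+\|\mathbf 1_{Z>vs}\,\eps E(t)\|_{L^1}\leq Ce^{-cs}.
\end{equation}
Indeed, if $t\geq-c_1T$ with $c_1>0$ small, the region $\{Z>vs\}$ is at distance at least $cs-C$ from both solitons. If $t\leq-c_1T$, we use proposition \ref{th:rate} and the pointwise bounds on $S$. In both cases, the powers of $|\eps|$ are handled by \eqref{eq:point} and the Gagliardo-Nirenberg inequality.

For the same reasons, $[(1+|x|)E]_t\leq Ce^{ct}$ for $t\leq0$. We integrate the local mass identity from $-\infty$ with the weight $\min(|x|,R)$, and let $R\to\infty$. This gives
\begin{equation}\label{eq:moment}
\int(1+|x|)|\eps(t)|^2\leq Ce^{ct}\qquad(t\leq0).
\end{equation}

\begin{lem}\label{th:poly}
For all $v>\rho_0$ and all $\nu>0$, $M_T(v,s)\leq Cs^{-\nu}$.
\end{lem}

\begin{proof}
Call $(\mathcal P_\nu)$ this statement for a given $\nu$ and all $v>\rho_0$. It suffices to check it for $s\leq2T$. Indeed, if $t\geq T$, then $M_T(v,t+T)\leq M_t(\frac{v+\rho_0}2,2t)$.

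Let $\rho_0<v'<v$. Let $g$ be a smooth convex function, vanishing on $(-\infty,v']$, such that $0\leq g''\leq1$ and $g''\not\equiv0$ is supported in $(v',v)$. With $w=\eps$, and with $g$ and its derivatives evaluated at $Z/s$, define
\[ X(s)=\int s\,g\,m\,dZ,\qquad Y(s)=\int\Big(\big(g-\tfrac Zsg'\big)m+g'j\Big)dZ . \]
The coefficients in $Y$ are bounded, so $Y(s)\to0$ as $s\to+\infty$ by \eqref{eq:hyp} and the $H^1$ bound. By \eqref{eq:moment}, $X(T/2)\leq Ce^{-cT}$. By \eqref{eq:laws} and \eqref{eq:E}, up to terms whose integral on $[s,+\infty)$ is $O(e^{-cs})$, we have $X'=Y$ and
\begin{equation}\label{eq:Y}
Y'=\frac1s\int g''\Big(4\int\Big|\partial_z\eps-\frac{iZ}{2s}\eps\Big|^2dx'-n\Big)dZ-\frac1{s^3}\int g''''\,m\,dZ .
\end{equation}
Moreover $M_T(v,s)\leq CX(s)/s$. So $(\mathcal P_\nu)$ follows as soon as $Y(s)\leq Cs^{-\nu}$.

\medskip
\emph{A first exponent.} Let $s_0\geq T/2$ be large and $\ell=s_0^{1-\delta}$, with $\delta>0$ small. We split $(s_0/s)g''(Z/s)$ by a smooth partition of unity in $(s,Z)$ at scale $\ell$. The pieces which meet $\{s=s_0\}$ or $\{s=2s_0\}$ contribute $O(\ell/s_0)$ to $Y(2s_0)-Y(s_0)$.

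There are $O(s_0^{2\delta})$ pieces in between. On each of them we replace $Z/s$ by a constant $\bar v$ inside the square in \eqref{eq:Y}, with a total error $O(\ell/s_0)$. The parenthesis in \eqref{eq:Y} then becomes the stress $\tau$ of the Galilean transform of $\eps$ in the frame of velocity $\bar v\theta$. By \eqref{eq:E}, lemma \ref{th:stress} applies to each piece, and
\[ Y(2s_0)-Y(s_0)\geq-Cs_0^{-\delta}-Cs_0^{2\delta-\gamma}. \]
We take $\delta=\gamma/3$ and sum over dyadic intervals. This gives $Y(s)\leq Cs^{-\delta}$, hence $(\mathcal P_\delta)$.

\medskip
\emph{Iteration.} Assume $(\mathcal P_\nu)$. By \eqref{eq:point}, $\int_{Z>v's}|n|\leq CD(t)M_T(v',s)^{1+\vartheta/2}$. We drop the square in \eqref{eq:Y} and integrate from $+\infty$, to get
\[ Y(s)\leq Cs^{-\nu(1+\vartheta/2)}+Cs^{-\nu-2}. \]
So $(\mathcal P_{\nu'})$ holds with $\nu'=\min(\nu(1+\vartheta/2),\nu+2)$, and the lemma follows.
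\end{proof}

\subsection{Step 2: Exponential decay at a small rate}

We now estimate the slow waves from the past and the fast waves from the future, in the spirit of Enss \cite{enss}.

\begin{lem}\label{th:exp}
There exists $c>0$ such that $M_T(\rho_1,s)\leq Ce^{-cT}$ for all $s\geq T/2$.
\end{lem}

\begin{proof}
We may assume that $T$ is large. Fix $\rho_0<\rho'<\rho''<\rho_1$, and a smooth function $\chi$ equal to $0$ on $(-\infty,\rho']$ and to $1$ on $[\rho'',+\infty)$. The function $w=\chi(Z/s)\eps$ is bounded in $H^1$. Its $L^2$ norm is $O(e^{-cT})$ at $s=T/2$, and tends to $0$ as $s\to+\infty$. It satisfies
\[ (i\partial_s+\Delta)w=\chi(Z/s)\,(E-F(\eps))+G_0+\partial_zG_1, \]
where $G_0$ and $G_1$ are supported in $\{\rho'\leq Z/s\leq\rho''\}$ and bounded by $C|\eps|$. By lemma \ref{th:poly}, \eqref{eq:point} and \eqref{eq:E}, the first term, $G_0$ and $G_1$ are bounded in $L^1_sL^2_x$, uniformly in $T$.

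Let $N(v)=\sup_{s\geq T/2}M_T(v,s)^{1/2}$. We claim that, for $\rho''\leq v<v+2\sigma\leq\rho_1$ and $0<\eta<1$,
\begin{equation}\label{eq:iter}
N(v+2\sigma)\leq C\Big(N(v)^{1+\vartheta/2}+e^{-cT}+\eta+\eta^{-1}e^{-\sigma^2T/8}\Big),
\end{equation}
with constants independent of $v$, $\sigma$, $\eta$ and $T$.

Let $\xi$ be the dual variable of $z$ and $2\xi_0=v+\sigma$. Consider the multipliers
\[ \pi_\pm(\xi)=e^{-\eta^2\xi^2}\sqrt{\tfrac T\pi}\int_{\pm(\xi_1-\xi_0)>0}e^{-T(\xi-\xi_1)^2}d\xi_1 . \]
They are bounded by $1$ on $\R$, and $\nld{w-\pi_+w-\pi_-w}\leq C\eta$. We express $\pi_-w(s)$ by Duhamel's formula from the time $T/2$, and $\pi_+w(s)$ by Duhamel's formula from $+\infty$. We split the source at time $s'$ into two parts.

\begin{itemize}
\item The part supported in $\{Z>vs'\}$ has a norm in $L^1L^2$ at most
\[ Ce^{-cT}+C\int D\,M_T(v,s')^{\frac{1+\vartheta}2}ds'\leq Ce^{-cT}+CN(v)^{1+\vartheta/2}. \]
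Here we used that $\int D\,M_T(\rho'',s')^{\vartheta/4}ds'\leq C$ by lemma \ref{th:poly}.

\item For the part supported in $\{Z\leq vs'\}$, we estimate the operators
\[ \mathbf 1_{Z>(v+2\sigma)s}\ e^{i(s-s')\Delta}\,\pi_\pm\,\partial_z^\alpha\ \mathbf 1_{Z\leq vs'},\qquad \alpha\in\{0,1\},\quad \pm(s'-s)\geq0, \]
on $L^2$, by conjugation with $e^{bZ}$, where $0<b\leq\sigma$. We have
\[ |(\xi+ib)^\alpha\pi_\pm(\xi+ib)|\leq C\eta^{-1}\exp\big(Tb^2-T(\mp(\xi-\xi_0))_+^2\big),\qquad |e^{-i(s-s')(\xi+ib)^2}|=e^{2b\xi(s-s')}. \]
Maximizing the product in $\xi$, we find that the norm is at most
\[ C\eta^{-1}\exp\Big(-b\sigma(s+s')+Tb^2+\frac{b^2(s-s')^2}T\Big). \]
Since $s+s'\geq T$, the choice $b=\frac{\sigma T}{4(s+s')}$ gives the bound $C\eta^{-1}e^{-\sigma^2T/8}$.
\end{itemize}
This proves \eqref{eq:iter}. Now define
\[ \delta_0=\frac1T,\qquad \delta_{n+1}=\delta_n^{1+\vartheta/4},\qquad \sigma_n^2=\frac{32}T\log\frac1{\delta_n},\qquad v^{(0)}=\rho'',\qquad v^{(n+1)}=v^{(n)}+2\sigma_n . \]
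We stop at the first $n_*$ such that $\delta_{n_*}<e^{-c'T}$. The numbers $\sigma_n$ grow geometrically, so $\sum_{n<n_*}\sigma_n\leq C\sqrt{c'}$. We fix $c'\leq c/2$ so small that $v^{(n_*)}\leq\rho_1$.

By lemma \ref{th:poly}, $N(v^{(0)})\leq\delta_0$. If $n<n_*$ and $N(v^{(n)})\leq\delta_n$, then \eqref{eq:iter} with $\eta=\delta_n^2$ gives
\[ N(v^{(n+1)})\leq4C\delta_n^{1+\vartheta/2}\leq\delta_{n+1}. \]
Hence $N(\rho_1)\leq e^{-c'T}$.
\end{proof}

We apply this lemma for all $T\geq2$, and use proposition \ref{th:rate} instead when $t<-T/2$. Summing over unit slabs, we find $b_0\in(0,k_1]$ such that
\begin{equation}\label{eq:b0}
\nld{e^{b_0z}\eps(t)}\leq C\max(1,e^{b_0\rho_1t})\qquad(t\in\R).
\end{equation}

\subsection{Step 3: Decay beyond the rate of the soliton}

The last step is an analytic continuation in the frequency variable. The splitting of frequencies used below is the one of Kenig, Ponce and Vega \cite{kpv} for exponentially weighted estimates.

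\begin{proof}[Proof of proposition \ref{th:decay}]
Fix $\mu'\in(a_*\rho_1,\mu)$, and consider the property
\begin{equation}\tag{$\mathcal Q_a$}
\sup_{t\in\R}e^{-\nu t}\nld{e^{az}\eps(t)}<\infty\quad\text{for all }\nu\in(a\rho_1,\mu').
\end{equation}
It holds for all small $a\geq0$, by interpolation between \eqref{eq:b0} and the unweighted bounds. Assume that it holds on $[0,a]$, where $0<a<a_*$. We prove that it holds on $[0,a']$, where $a'=\min(a+\vartheta b_0,a_*)$. Since $\mu'$ is arbitrary, this implies the proposition.

By \eqref{eq:eps}, $|G|\leq C(|U|+|\eps|+|\eps|^{p-1})|\eps|+|S|$. By \eqref{eq:point} and \eqref{eq:b0}, for $0\leq c\leq\vartheta b_0$,
\[ e^{cz}(|U|+|\eps|+|\eps|^{p-1})\leq CD(t)\max(1,e^{c\rho_1t}). \]
Together with \eqref{eq:S}, this gives
\begin{equation}\label{eq:G}
\int_\R e^{-\nu t}\nld{e^{bz}G(t)}\,dt<\infty\quad\text{for }0<b\leq a'\text{ and }b\rho_1<\nu<\mu',
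\end{equation}
locally uniformly in $(b,\nu)$.

Fix $t$. For $K=\xi'+(\xi+ib)\theta$, with $\xi'\perp\theta$ real, define
\[ \mathcal F_-(K)=-i\int_{-\infty}^te^{-i(t-t')K\cdot K}\widehat G(t',K)\,dt',\qquad \mathcal F_+(K)=i\int_t^{+\infty}e^{-i(t-t')K\cdot K}\widehat G(t',K)\,dt'. \]
The exponential has modulus $e^{2b\xi(t-t')}$. We view $\mathcal F_\pm$ as functions of $\xi+ib$ with values in $L^2(d\xi')$. By \eqref{eq:G}, in the strip $0<b<a'$, the function $\mathcal F_-$ is holomorphic for $2\xi<\mu'/a'$, and $\mathcal F_+$ is holomorphic for $2\xi>\rho_1$. These two half-strips overlap.

For $0<b<a$, both functions coincide with $\widehat\eps(t,K)$ on their domains. This is Duhamel's formula, in which the terms at $t'=\pm\infty$ vanish by $(\mathcal Q_b)$. Hence $\mathcal F_-=\mathcal F_+$ on the whole overlap, and $\widehat\eps(t)$ extends holomorphically to the strip $0<b<a'$.

Let $\rho\in(\rho_1,\mu'/a')$. We use $\mathcal F_-$ for $2\xi\leq\rho$ and $\mathcal F_+$ for $2\xi>\rho$. The $L^2$ norm of the extension at height $b$ is then at most
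\[ C\int_\R e^{b\rho(t-t')}\nld{e^{bz}G(t')}\,dt'\leq Ce^{b\rho t}, \]
uniformly for $b\in[a/2,a')$. The Paley-Wiener theorem gives $(\mathcal Q_{a'})$. The intermediate values follow by H\"older's inequality.
\end{proof}

\section{Conclusion}\label{sec:end}

\subsection{Proof of theorem \ref{th:main}}

We show that proposition \ref{th:decay} forces the scattering amplitude to vanish.

\medskip
\emph{Step 1. Test functions.} Let $\xi'\perp\theta$ be real and small, and let $\lambda$ lie in a small disk centered at $\lambda_*$. Set
\[ K(\lambda,\xi')=\xi'+\theta\sqrt{i\lambda-\omega_2-|\xi'|^2}, \]
with the determination close to $\kappa$. Given a smooth function $\varphi(\xi')$ supported close to $0$, define
\[ \psi^0_\lambda=\int\varphi(\xi')\,e_{-K(\lambda,\xi')}\,d\xi',\qquad \psi_\lambda=\psi_\lambda^0-\cH(\lambda)^{-1}W\psi^0_\lambda . \]
Since $K\cdot K=i\lambda-\omega_2$, we have $\cH(\lambda)\psi_\lambda=0$.

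Let $a_0\in(0,k_1/2)$ be so small that $e^{-a_0z}\cH(\lambda)e^{a_0z}$ is still invertible, and let $\varpi=e^{a_0z}+e^{a_*z}$. The imaginary part of the square root stays in a compact subset of $(a_0,a_*)$. So $\psi_\lambda^0/\varpi\in H^2$, by Plancherel's theorem in $x'$. Moreover $e^{-a_0z}W\psi^0_\lambda\in L^2$ by \eqref{eq:A}. Therefore $\lambda\mapsto\psi_\lambda/\varpi$ is holomorphic with values in $H^2$.

\medskip
\emph{Step 2. Analytic continuation.} Let $h=e^{-i\omega_2t}\eps$ and $r=e^{-i\omega_2t}R_1$, and set $H=(h,\bar h)$ and $\mathbf r=(r,\bar r)$. For $t\leq-1$, equation \eqref{eq:eps} reads
\begin{equation}\label{eq:H}
(iJ\partial_t+\Delta-\omega_2+W)H=-W\mathbf r+\mathcal E,
\end{equation}
where
\[ |\mathcal E|\leq C|S-DF(R_2)R_1|+C\big(|U_1|+|U_2-R_2|+|\eps|+|\eps|^{p-1}\big)|\eps| . \]
We have $e^{a_0z}|U_1|\leq Ce^{a_0(\theta\cdot v_1)t}$, and the other terms in the parenthesis are bounded by $CD(t)e^{ct}$. By proposition \ref{th:decay} and \eqref{eq:S2}, there is $\delta>0$ such that
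\[ [\varpi\mathcal E]_t\leq Ce^{(\mu+\delta)t}. \]

Let $\Re\lambda<\mu$. We pair \eqref{eq:H} with $e^{-\lambda t}\psi_\lambda$ and integrate on $(-\infty,-1]$. The matrices $J$ and $W$ are symmetric, and the boundary term at $-\infty$ vanishes by proposition \ref{th:decay}. We obtain
\[ \mathcal I(\lambda):=\int_{-\infty}^{-1}e^{-\lambda t}\langle W\mathbf r(t),\psi_\lambda\rangle\,dt=\int_{-\infty}^{-1}e^{-\lambda t}\langle\mathcal E(t),\psi_\lambda\rangle\,dt-ie^{\lambda}\langle JH(-1),\psi_\lambda\rangle . \]
The right-hand side is holomorphic in a full neighborhood of $\lambda_*$. In particular,
\begin{equation}\label{eq:bounded}
\mathcal I'(\lambda_*-\sigma)=O(1)\quad\text{as }\sigma\downarrow0 .
\end{equation}

\emph{Step 3. The singularity at $\lambda_*$.} Let $K_0=\kappa\theta_0$. For fixed $x$, we have $r_1=V|t|+\theta_0\cdot(x-x_1)+o(1)$ as $t\to-\infty$. By \eqref{eq:Q} and \eqref{eq:kappa}, there is $c_0\neq0$ such that
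\[ e^{-\lambda_*t}|t|^{\frac{d-1}2}\,r(t,x)\longrightarrow c_0e^{iK_0\cdot x}. \]
The left-hand side is bounded by $C(1+|x|)e^{-k_1\theta_0\cdot x}$. By \eqref{eq:astar}, the convergence holds in $L^2$ after multiplication by $\varpi|W|$.

Let $\gamma=\frac{5-d}2\in\{1,\frac32\}$. We compute $\mathcal I'(\lambda_*-\sigma)$ up to $o(\sigma^{-\gamma})$. The derivative of $\psi_\lambda$ gives a negligible term, since it lacks a factor $|t|$. The component $\bar r$ is also negligible, since its leading term carries the factor $e^{(\bar\lambda_*-\lambda_*)t}$, which oscillates because $\lambda_*\notin\R$. Hence
\[ \mathcal I'(\lambda_*-\sigma)=c_0\langle We_{K_0},\psi_{\lambda_*}\rangle\int_1^{+\infty}t^{\gamma-1}e^{-\sigma t}dt+o(\sigma^{-\gamma}). \]
The integral is equivalent to a positive multiple of $\sigma^{-\gamma}$. By \eqref{eq:bounded} and \eqref{eq:amp},
\[ 0=\langle We_{K_0},\psi_{\lambda_*}\rangle=\int\varphi(\xi')\,\cA(K(\lambda_*,\xi'),K_0)\,d\xi'. \]
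Since $\varphi$ is arbitrary, $\cA(K(\lambda_*,\xi'),K_0)=0$ for all small real $\xi'$.

Finally, take $\xi'=s(-\sin\phi_0,\cos\phi_0)$ with $s$ real and small. Then $K(\lambda_*,\xi')=K(\phi)$, where $\kappa\sin(\phi-\phi_0)=s$. So the function of proposition \ref{th:amp} vanishes on a curve through $\phi_0$, and hence vanishes identically. This contradiction shows that \eqref{eq:hyp} is false, and proves theorem \ref{th:main}.\qed

\subsection{Corollaries and remarks}

\begin{proof}[Proof of corollary \ref{th:pure}]
Suppose that $u$ converges to $\sum R_j^+$, with velocities $v_1^+,\dots,v_N^+$. Then $u$ is bounded in $H^1$, and theorem \ref{th:main} gives
\begin{equation}\label{eq:hull}
\max_j\ \theta\cdot(v_j^+-v_2)\geq V
\end{equation}
for all unit vectors $\theta$ with $0<\theta\cdot\theta_0<1$. By continuity, this holds whenever $\theta\cdot\theta_0\geq0$.

By conservation of mass and momentum, the vector
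\[ \bar v=\frac{\nld{Q_1}^2v_1+\nld{Q_2}^2v_2}{\nld{Q_1}^2+\nld{Q_2}^2} \]
is a convex combination of the $v_j^+$. If $N\leq d$, the $v_j^+$ lie in an affine hyperplane, which therefore contains $\bar v$. Let $\theta$ be a unit normal to this hyperplane such that $\theta\cdot\theta_0\geq0$. Then, for all $j$,
\[ \theta\cdot(v_j^+-v_2)=\theta\cdot(\bar v-v_2)\leq|\bar v-v_2|<V, \]
which contradicts \eqref{eq:hull}.

For the cubic equation in dimension two, all solitons have the same mass, by scaling and uniqueness of the positive solution \cite{kwong}. So necessarily $N=2$.
\end{proof}

\begin{rem}
The same proof excludes any number of outgoing solitons whose velocities lie in a hyperplane. It also allows arbitrary time-dependent phases, and positions $v_j^+t+o(t)$ with possibly equal velocities, provided that the mutual distances tend to infinity.
\end{rem}

\begin{rem}
The assumption $d\geq2$ is used to choose a direction $\theta$ with $0<\theta\cdot\theta_0<1$, and to vary the scattering angle in proposition \ref{th:amp}. It cannot be removed, since corollary \ref{th:pure} with $N=2$ is false for the cubic equation on the line \cite{zs}.
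\end{rem}

\begin{thebibliography}{99}
\small
\bibitem{afs} W. K. Abou Salem, J. Fr\"ohlich and I. M. Sigal. Colliding solitons for the nonlinear Schr\"odinger equation. \emph{Comm. Math. Phys.} 291, 2009.
\bibitem{cazenave} T. Cazenave. \emph{Semilinear Schr\"odinger equations}. Courant Lecture Notes 10, 2003.
\bibitem{cgt} J. Colliander, M. Grillakis and N. Tzirakis. Tensor products and correlation estimates with applications to nonlinear Schr\"odinger equations. \emph{Comm. Pure Appl. Math.} 62, 2009.
\bibitem{combet} V. Combet. Construction and characterization of solutions converging to solitons for supercritical gKdV equations. arXiv:0907.5486.
\bibitem{combet:multi} V. Combet. Multi-soliton solutions for the supercritical gKdV equations. arXiv:1002.2354.
\bibitem{cf} R. C\^ote and X. Friederich. On smoothness and uniqueness of multi-solitons of the non-linear Schr\"odinger equations. \emph{Comm. Partial Differential Equations} 46, 2021.
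\bibitem{cotelecoz} R. C\^ote and S. Le Coz. High-speed excited multi-solitons in nonlinear Schr\"odinger equations. \emph{J. Math. Pures Appl.} 96, 2011.
\bibitem{cmm} R. C\^ote, Y. Martel and F. Merle. Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations. \emph{Rev. Mat. Iberoam.} 27, 2011.
\bibitem{duymerle} T. Duyckaerts and F. Merle. Dynamic of threshold solutions for energy-critical NLS. \emph{Geom. Funct. Anal.} 18, 2009.
\bibitem{duy} T. Duyckaerts and S. Roudenko. Threshold solutions for the focusing 3D cubic Schr\"odinger equation. \emph{Rev. Mat. Iberoam.} 26, 2010.
\bibitem{enss} V. Enss. Asymptotic completeness for quantum mechanical potential scattering I. \emph{Comm. Math. Phys.} 61, 1978.
\bibitem{gjls} F. Gesztesy, C. K. R. T. Jones, Y. Latushkin and M. Stanislavova. A spectral mapping theorem and invariant manifolds for nonlinear Schr\"odinger equations. \emph{Indiana Univ. Math. J.} 49, 2000.
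\bibitem{kpv} C. E. Kenig, G. Ponce and L. Vega. On unique continuation for nonlinear Schr\"odinger equations. \emph{Comm. Pure Appl. Math.} 56, 2003.
\bibitem{kwong} M. K. Kwong. Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$. \emph{Arch. Rational Mech. Anal.} 105, 1989.
\bibitem{martel:N} Y. Martel. Asymptotic $N$-soliton-like solutions of the subcritical and critical generalized Korteweg-de Vries equations. \emph{Amer. J. Math.} 127, 2005.
\bibitem{martel:icm} Y. Martel. Interaction of solitons from the PDE point of view. \emph{Proceedings of the ICM}, 2018.
\bibitem{mm:nls} Y. Martel and F. Merle. Multi solitary waves for nonlinear Schr\"odinger equations. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 23, 2006.
\bibitem{mm:annals} Y. Martel and F. Merle. Description of two soliton collision for the quartic gKdV equation. \emph{Ann. of Math.} 174, 2011.
\bibitem{mm:inv} Y. Martel and F. Merle. Inelastic interaction of nearly equal solitons for the quartic gKdV equation. \emph{Invent. Math.} 183, 2011.
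\bibitem{mm:imrn} Y. Martel and F. Merle. On the nonexistence of pure multi-solitons for the quartic gKdV equation. arXiv:1409.7876.
\bibitem{mm:wave} Y. Martel and F. Merle. Inelasticity of soliton collisions for the 5D energy critical wave equation. \emph{Invent. Math.} 214, 2018.
\bibitem{merle} F. Merle. Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity. \emph{Comm. Math. Phys.} 129, 1990.
\bibitem{munoz} C. Mu\~noz. On the inelastic 2-soliton collision for gKdV equations with general nonlinearity. arXiv:0903.1240.
\bibitem{perelman} G. Perelman. Two soliton collision for nonlinear Schr\"odinger equations in dimension 1. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 28, 2011.
\bibitem{pv} F. Planchon and L. Vega. Bilinear virial identities and applications. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 42, 2009.
\bibitem{zs} V. E. Zakharov and A. B. Shabat. Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media. \emph{Soviet Physics JETP} 34, 1972.
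\end{thebibliography}

\end{document}
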